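\documentclass[reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem,dsfont}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathds 1}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\avg}[1]{\langle#1\rangle}
\newcommand{\bk}{\mathbf k}
\newcommand{\bl}{\mathbf l}
\newcommand{\bm}{\mathbf m}
\newcommand{\bj}{\mathbf j}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\allowdisplaybreaks

\begin{document}

\title[Sharp multi-parameter weighted estimates]{Sharp Weighted Estimates for Multi-Parameter Fractional Integrals and Bi-Parameter Sparse Operators}
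\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact dependence on the rectangle $A_{pq}$-characteristic of the norms of $n$-parameter fractional integrals, square functions and maximal operators. The power is the same as for one parameter, and not $n$ times as large; the additional parameters cost only an explicit logarithm. On the diagonal $p=q$, we show that the one-parameter power is also the sharp one for bi-parameter sparse operators and for the Bergman projection of the bidisc.
\end{abstract}

\maketitle

\section{Introduction}

We determine how the weighted $L^p\to L^q$ norms of the \emph{multi-parameter} operators
\begin{equation}\label{eq:op}
 A^{r,\alpha}f=\Bigl(\sum_{R\in\mathcal D}\Bigl(|R|^{-\alpha}\int_R|f|\Bigr)^r\one_R\Bigr)^{1/r}
\end{equation}
depend on the weight. Here $\R^d=\R^{d_1}\times\dots\times\R^{d_n}$, a \emph{rectangle} is a product of cubes $Q_i\subset\R^{d_i}$, and $\mathcal D$ is a product of dyadic grids. For $r=2$ this is a fractional square function. The cases $r=1$ and $r=\infty$ are dyadic models of the product fractional integral and of the strong fractional maximal operator,
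\[
 \mathbf If(x)=\int_{\R^d}\frac{f(y)\,dy}{\prod_i|x_i-y_i|^{\alpha d_i}},\qquad
 \mathbf Mf(x)=\sup_{R\ni x}|R|^{-\alpha}\int_R|f|.
\]
The weight is measured by its rectangle characteristic
\[
 [w]_{pq}=\sup_R\avg{w^q}_R^{1/q}\avg{w^{-p'}}_R^{1/p'},
\]
where $\avg{\cdot}_R$ is the mean over $R$. Put $\Psi(t)=t\log^{n-1}(e+t)$.

\begin{theorem}\label{thm:main}
Let $1<p<q<\infty$, $\alpha=\frac1q+\frac1{p'}$, $1\le r\le\infty$ and $\frac1s=(\frac1r-\frac1p)_+$. Then
\begin{equation}\label{eq:main}
 \norm{A^{r,\alpha}}_{L^p(w^p)\to L^q(w^q)}\lesssim [w]_{pq}\,\Phi([w]_{pq}),\qquad
 \Phi(t):=\Psi(t^{p'})^{1/q}+\Psi(t^q)^{1/s}.
\end{equation}
For the standard grids, the supremum of these norms over $[w]_{pq}\le t$ is comparable to $t\,\Phi(t)$ for all $t\ge1$.
\end{theorem}

\begin{corollary}\label{cor:frac}
With $p,q,\alpha$ as above, and for all $t\ge1$,
\begin{align*}
 \sup_{[w]_{pq}\le t}\norm{\mathbf I}_{L^p(w^p)\to L^q(w^q)}&\simeq t^{1+\max(\frac{p'}q,\frac q{p'})}\bigl(\log(e+t)\bigr)^{\frac{n-1}{\min(q,p')}},\\
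 \sup_{[w]_{pq}\le t}\norm{\mathbf M}_{L^p(w^p)\to L^q(w^q)}&\simeq t^{1+\frac{p'}q}\bigl(\log(e+t)\bigr)^{\frac{n-1}q}.
\end{align*}
\end{corollary}

On the diagonal $p=q$ we have $\alpha=1$, and the sum has to be restricted to a sparse family. For a product $\cS=\cS_1\times\cS_2$ of sparse families (Definition~\ref{def:sparse}), let
\[
 A_\cS f=\sum_{R\in\cS}\avg f_R\one_R,\qquad
 [w]_{A_p(\cS)}=\sup_{R\in\cS}\avg w_R\avg{w^{1-p'}}_R^{p-1}.
\]

\begin{theorem}\label{thm:diag}
Let $1<p<\infty$ and $K=[w]_{A_p(\cS)}$. Then
\begin{equation}\label{eq:diag}
 \norm{A_\cS}_{L^p(w)\to L^p(w)}\lesssim K^{\max(1,\frac1{p-1})}\log^7(e+K).
\end{equation}
The power of $K$ is sharp, and the logarithm cannot be omitted.
\end{theorem}

\begin{corollary}\label{cor:bergman}
The bound \eqref{eq:diag} holds for the Bergman projection of the bidisc, with $K$ the B\'ekoll\'e--Bonami characteristic over products of two Carleson boxes. The power of $K$ is again sharp.
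\end{corollary}

These results compare with earlier work as follows.
\begin{itemize}
\item For $n=1$, Corollary~\ref{cor:frac} is due to Lacey, Moen, P\'erez and Torres \cite{LMPT}. For sparse families of cubes and general $r$, the bound \eqref{eq:main} follows from the two-weight theorem of Fackler and Hyt\"onen \cite{FH}, who also proved its sharpness for $r=2$.
\item For $n\ge2$, iterating \cite{LMPT} gives $n$ times the power in Corollary~\ref{cor:frac}. For $n=2$ this is the bound of Sawyer and Wang \cite{SW17}, and it is the best that we know of. We recall the doubled power being called optimal in a version of \cite{SW17}. It is optimal in terms of the largest one-parameter characteristic of a \emph{slice} of $w$, as tensor products of power weights show. But the rectangle characteristic of a tensor product is the product of the characteristics of its factors, so these examples only give the one-parameter power of $[w]_{pq}$.
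\item With one parameter, \eqref{eq:diag} holds without the logarithm, both for sparse operators \cite{CMP} and for the Bergman projection \cite{PR}. Iteration again doubles the power; for $p=2$ it gives $K^2$ where we obtain $K^{1+o(1)}$. Related bounds on a domain with product structure are in \cite{HW}.
\end{itemize}

Several neighbouring questions lie outside our results.
\begin{itemize}
\item Two-weight inequalities for positive product operators have been studied under bump, reverse doubling or product hypotheses \cite{KM,SW20,TY}, and through testing conditions for product coefficients \cite{MPVZ,PP}. We consider a single weight, which has no product structure.
\item Theorem~\ref{thm:diag} does not cover the strong maximal operator or bi-parameter singular integrals, where sparse domination meets the obstruction found in \cite{BCOR}.
\item On the diagonal we determine neither the best power of the logarithm nor the sharp power of $K$ for $n\ge3$.
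\end{itemize}

We follow the scheme of \cite{FH}, which builds on \cite{HL}. One passes from the operator norm to testing constants, and then estimates these by spending the characteristic on disjoint portions of the cubes. The outcome there is a \emph{sum} of two terms, one for each of the two dual weights. Our main observation is that the disjoint portions of rectangles form a grid, and that the characteristic controls the \emph{product} of the side lengths of this grid. The losses in the different variables thus share a single budget. On the diagonal we also factor the operator through all the points of such a grid, and we apply a refined form of the sum estimate of \cite{FH} in each row and each column.

Section~\ref{sec:prelim} fixes notation. The upper bound in Theorem~\ref{thm:main} is proved in Sections~\ref{sec:testing} and~\ref{sec:constants}, the diagonal case in Section~\ref{sec:diag}, and all lower bounds in Section~\ref{sec:sharp}.

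\section{Preliminaries}\label{sec:prelim}

Weights are positive and finite almost everywhere, and all test functions are non-negative. Implied constants may depend on the dimensions, the exponents and the sparseness parameter. By monotone convergence, we may take all families of rectangles to be finite. Inequalities between vectors are meant coordinatewise.

In Sections~\ref{sec:testing} and~\ref{sec:constants} we write $\omega=w^q$, $\sigma=w^{-p'}$ and $W=[w]_{pq}\ge1$. The norm in \eqref{eq:main} is that of $A^{r,\alpha}(\cdot\,\sigma)\colon L^p(\sigma)\to L^q(\omega)$. For measurable sets $E$ and rectangles $R$, H\"older's inequality and the definition of $W$ give
\begin{equation}\label{eq:holder}
 |E|^\alpha\le\omega(E)^{1/q}\sigma(E)^{1/p'},\qquad \omega(R)^{1/q}\sigma(R)^{1/p'}\le W|R|^\alpha.
\end{equation}
The logarithms come from the elementary count
\begin{equation}\label{eq:count}
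 \#\{\bk\in\{1,2,\dots\}^\nu:k_1\cdots k_\nu\le U\}\simeq U\log^{\nu-1}(e+U),\qquad U,\nu\ge1.
\end{equation}

Fix $z\in\R^d$, and let $Q^i_k$ be the dyadic cube of side $2^k$ containing $z_i$. The \emph{tower} at $z$ consists of the rectangles $R_\bk=\prod_iQ^i_{k_i}$, $\bk\in\mathbb Z^n$. Its \emph{shells}
\[
 E_\bk=\prod_i(Q^i_{k_i}\setminus Q^i_{k_i-1})
\]
are pairwise disjoint, and $|E_\bk|\simeq|R_\bk|$. We put $\kappa(x)=\bk$ for $x\in E_\bk$; note that $\kappa_i(x)$ depends only on $x_i$.

\begin{definition}\label{def:sparse}
A countable family $\mathcal Q$ of sets of finite positive measure in a $\sigma$-finite measure space is \emph{sparse} if any two of its members are nested or disjoint, and there are pairwise disjoint $E_Q\subset Q$ with $|E_Q|\ge\eta|Q|$, for a fixed $\eta>0$.
\end{definition}

The \emph{generation} $m(Q)$ is the number of members that strictly contain $Q$. Let $\tau_j$ be the sum of $|Q|$ over $Q\subset P$ with $m(Q)-m(P)\ge j$. Sparseness gives $\eta\tau_j\le\tau_j-\tau_{j+1}$, and hence
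\begin{equation}\label{eq:decay}
 \tau_j\le\eta^{-1}(1-\eta)^j|P|.
\end{equation}

\begin{remark}\label{rem:models}
Every cube in $\R^{d_i}$ is contained in a comparable cube from one of $3^{d_i}$ fixed dyadic grids. Hence $\mathbf If$ and $\mathbf Mf$ are dominated by sums of $3^d$ operators \eqref{eq:op}, with $r=1$ and $r=\infty$, respectively. Conversely, $A^{1,\alpha}f\lesssim\mathbf If$ and $A^{\infty,\alpha}f\le\mathbf Mf$. So Corollary~\ref{cor:frac} follows from Theorem~\ref{thm:main}. Since $A^{r,\alpha}\le A^{p,\alpha}$ for $r\ge p$, it is enough to prove \eqref{eq:main} for $1\le r\le p$.
\end{remark}

\section{Reduction of the Operator Norm to Testing Constants}\label{sec:testing}

Consider a tower and a splitting of the variables into two groups $\cI$ and $\cJ$. We write the rectangles of the tower as $R_{\bk,\bl}=P_\bk\times P'_\bl$, where $\bk\in\mathbb Z^\cI$ and $\bl\in\mathbb Z^\cJ$. An empty group contributes a single index and a factor of measure one. For a base index $(\bm,\bm')$, let
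\begin{equation}\label{eq:xizeta}
 \xi_\bk=\frac{\omega(R_{\bk,\bm'})^{1/q}}{|P_\bk|^\alpha}\quad(\bk\ge\bm),\qquad
 \zeta_\bl=\frac{\sigma(R_{\bm,\bl})^{1/p'}}{|P'_\bl|^\alpha}\quad(\bl\ge\bm').
\end{equation}

\begin{proposition}\label{prop:testing}
Let $1<p<q<\infty$ and $1\le r\le p$. Then
\[
 \norm{A^{r,\alpha}(\cdot\,\sigma)}_{L^p(\sigma)\to L^q(\omega)}\lesssim\mathcal T:=\sup\norm\xi_{\ell^q}\norm\zeta_{\ell^s},
\]
where the supremum is over all towers, splittings and base indices.
\end{proposition}

For $n=r=1$ these are the classical tail conditions of \cite{GK}. We prove the proposition in two steps. Both exploit $p<q$ by cutting the test functions into pieces of small mass, in the spirit of Christ and Kiselev \cite{CK}.

For a finite family $\cR\subset\mathcal D$ put
\[
 \Lambda_\cR(f,g)=\sum_{R\in\cR}\Bigl(|R|^{-\alpha}\int_Rf\sigma\Bigr)^r\int_Rg\omega.
\]
Let $N(\cR)<\infty$ be its supremum over the unit balls of $L^p(\sigma)$ and $L^{(q/r)'}(\omega)$. By duality, this is the $r$th power of the norm of the corresponding part of $A^{r,\alpha}(\cdot\,\sigma)$.

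Given $f,g$ in these unit balls, let $\lambda_i$ be the $i$th marginal of the measure $f^p\sigma+g^{(q/r)'}\omega$. It has no atoms, and its mass is at most $2$. For $F\subset\R^{d_i}$ let $\tilde F=\{x:x_i\in F\}$, and put $\gamma=r/p-r/q>0$. By homogeneity,
\[
 \Lambda_\cR(f\one_{\tilde F},g\one_{\tilde F})\le N(\cR)\lambda_i(F)^{1+\gamma}.
\]
Thus, for any disjoint sets $F$ with $\lambda_i(F)\le\varepsilon$,
\begin{equation}\label{eq:absorb}
 \sum_F\Lambda_\cR(f\one_{\tilde F},g\one_{\tilde F})\le2\varepsilon^\gamma N(\cR).
\end{equation}

\begin{lemma}\label{lem:tower}
We have $N(\cR)\lesssim\sup_zN(\cR_z)$, where $\cR_z=\{R\in\cR:z\in R\}$.
\end{lemma}

\begin{proof}
Call the $i$th side $Q$ of a rectangle in $\cR$ \emph{light} if $\lambda_i(Q)\le\varepsilon$, and \emph{heavy} otherwise. Apply \eqref{eq:absorb} to the maximal light sides. It shows that the rectangles whose $i$th side is light contribute at most $2\varepsilon^\gamma N(\cR)$.

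The minimal heavy $i$th sides are disjoint, so there are at most $2/\varepsilon$ of them. Choose a point in each. Every rectangle with only heavy sides then contains one of at most $(2/\varepsilon)^n$ points. Therefore
\[
 N(\cR)\le2n\varepsilon^\gamma N(\cR)+(2/\varepsilon)^n\sup_zN(\cR_z),
\]
and we take $\varepsilon$ small enough to absorb the first term.
\end{proof}

\begin{lemma}\label{lem:rankone}
If $\cR$ is a finite part of a tower, then $N(\cR)\lesssim\mathcal T^r$.
\end{lemma}

\begin{proof}
We may discard $f$ and $g$ outside the union of the shells. For each $i$, divide the domain of $\kappa_i$ into sets $F^i_1,\dots,F^i_M$ with $\lambda_i(F^i_j)\le2/M$, so that the values of $\kappa_i$ on $F^i_j$ do not exceed those on $F^i_{j'}$ when $j<j'$. This is possible because $\lambda_i$ has no atoms.

Write $g=\sum_\bj g_\bj$, where $g_\bj$ is the restriction of $g$ to $\prod_iF^i_{j_i}$. For each $\bj$ we have
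\[
 f\le\sum_if\one_{\tilde F^i_{j_i}}+\sum_\cI f_{\bj,\cI}.
\]
Here $f_{\bj,\cI}$ is the restriction of $f$ to the points whose $i$th coordinate lies in a set preceding $F^i_{j_i}$ for $i\in\cI$, and in a set following it for $i\notin\cI$. The form $\Lambda_\cR$ is linear in $g$, so \eqref{eq:absorb} gives
\begin{equation}\label{eq:blocks}
 \Lambda_\cR(f,g)\le CM^{-\gamma}N(\cR)+C\sum_{\bj,\cI}\Lambda_\cR(f_{\bj,\cI},g_\bj),
\end{equation}
with $C$ independent of $M$. Fix $M$ so large that the first term can be absorbed. It remains to bound a single non-zero term of the sum.

For such a term there is an index $(\bm,\bm')$ such that $h=f_{\bj,\cI}$ is supported in $\{\kappa_\cI\le\bm,\ \kappa_\cJ\ge\bm'\}$, while $g_\bj$ is supported in
\[
 G=\{\kappa_\cI\ge\bm,\ \kappa_\cJ\le\bm'\}.
\]
Let $h_\bl$ be the $L^p(\sigma)$ norm of $h$ on $\{\kappa_\cJ=\bl\}$. This part of $h$ lives in $R_{\bm,\bl}$. Hence, for all $\bk$ and $\bl$,
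\[
 |P'_\bl|^{-\alpha}\int_{R_{\bk,\bl}}h\sigma\le\sum_{\bm'\le\bl'\le\bl}\Bigl(\frac{|P'_{\bl'}|}{|P'_\bl|}\Bigr)^\alpha h_{\bl'}\zeta_{\bl'}.
\]
By the inequalities of Young and H\"older, the $\ell^r$ norm in $\bl$ of the right side is at most $C\norm\zeta_{\ell^s}$.

A point with $\kappa_\cI=\bk$ belongs only to rectangles $R_{\bk',\bl}$ with $\bk'\ge\bk$. At such a point, the operator associated with $\cR$, applied to $h\sigma$, is therefore at most $C|P_\bk|^{-\alpha}\norm\zeta_{\ell^s}$. Since $G\cap\{\kappa_\cI=\bk\}\subset R_{\bk,\bm'}$, its $L^q(\omega)$ norm on $G$ is at most $C\norm\xi_{\ell^q}\norm\zeta_{\ell^s}$. This gives $\Lambda_\cR(h,g_\bj)\lesssim\mathcal T^r$.
\end{proof}

Proposition~\ref{prop:testing} is the combination of the two lemmas.

\section{Sharp Bounds for the Testing Constants}\label{sec:constants}

So far the relation between $\omega$ and $\sigma$ has played no role. It enters through the next lemma, in which all the variables are treated at once.

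\begin{lemma}\label{lem:budget}
In the setting of \eqref{eq:xizeta}, let
\[
 S(\bk)=\prod_{i\in\cI}(k_i-m_i+1),\qquad T(\bl)=\prod_{i\in\cJ}(l_i-m'_i+1).
\]
Then, for every integer $j\ge1$,
\[
 \xi_\bk\zeta_\bl\le C_jW\min\Bigl(1,\frac W{S(\bk)^{1/p'}T(\bl)^{1/q}}\Bigr)^j.
\]
\end{lemma}

\begin{proof}
For arbitrary indices define
\[
 \Omega(\bk,\bl)=\frac{\omega(R_{\bk,\bl})^{1/q}}{|P_\bk|^\alpha},\qquad
 \Sigma(\bk,\bl)=\sup_{\bl'\ge\bl}\frac{\sigma(R_{\bk,\bl'})^{1/p'}}{|P'_{\bl'}|^\alpha}.
\]
The function $\Sigma$ increases in $\bk$ and decreases in $\bl$. Since $\Omega$ increases in $\bl$, \eqref{eq:holder} gives $\Omega\Sigma\le W$. Consequently
\begin{equation}\label{eq:ratio}
 \xi_\bk\zeta_\bl\le W\,\frac{\Sigma(\bm,\bl)}{\Sigma(\bk,\bm')}\le W.
\end{equation}

Let $\bk_0\le\bk_1$ and $\bl_0\le\bl_1$, and let $S$ and $T$ be the numbers of lattice points in the boxes $[\bk_0,\bk_1]$ and $[\bl_0,\bl_1]$. We claim that
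\begin{equation}\label{eq:step}
 S^{1/p'}T^{1/q}\,\Sigma(\bk_0,\bl_1)\lesssim W\,\Sigma(\bk_1,\bl_0).
\end{equation}
For $\bk$ and $\bl$ in these boxes, put
\[
 u_{\bk\bl}=|P'_\bl|^{-\alpha p'}\sigma(E_{\bk,\bl}),\qquad v_{\bk\bl}=|P_\bk|^{-\alpha q}\omega(E_{\bk,\bl}).
\]
By \eqref{eq:holder}, $u_{\bk\bl}^{1/(\alpha p')}v_{\bk\bl}^{1/(\alpha q)}\gtrsim1$. As the shells are disjoint,
\[
 \sum_\bk u_{\bk\bl}\le\Sigma(\bk_1,\bl_0)^{p'},\qquad
 \sum_\bl v_{\bk\bl}\le\Omega(\bk,\bl_1)^q\le\Bigl(\frac W{\Sigma(\bk_0,\bl_1)}\Bigr)^q.
\]
We sum over both boxes and use H\"older's inequality with the conjugate exponents $\alpha p'$ and $\alpha q$. This yields
\[
 (ST)^\alpha\lesssim T^{1/p'}\Sigma(\bk_1,\bl_0)\cdot S^{1/q}\frac W{\Sigma(\bk_0,\bl_1)},
\]
which is \eqref{eq:step}.

Now move from $(\bk,\bm')$ to $(\bm,\bl)$ in $j$ steps, dividing the distance in each coordinate as evenly as possible. The boxes of each step have $S\ge j^{-n}S(\bk)$ and $T\ge j^{-n}T(\bl)$ points. Applying \eqref{eq:step} to each step and inserting the result in \eqref{eq:ratio} completes the proof.
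\end{proof}

\begin{theorem}\label{thm:constants}
For $1\le r\le p$ we have $\mathcal T\lesssim W\Phi(W)$.
\end{theorem}

\begin{proof}
For $V\ge1$, let $\chi_V$ be the indicator of the set $\{(\bk,\bl):S(\bk)^{1/p'}T(\bl)^{1/q}\le V\}$. By Lemma~\ref{lem:budget},
\[
 \xi_\bk\zeta_\bl\lesssim W\sum_{h\ge0}2^{-hj}\chi_{2^hW}(\bk,\bl)
\]
with $j$ as large as we like. Since $\Phi(2^hW)\lesssim2^{Ch}\Phi(W)$, it suffices to show that the $\ell^q_\bk(\ell^s_\bl)$ norm of $\chi_V$ is at most $C\Phi(V)$.

If $\cJ$ or $\cI$ is empty, this is immediate from \eqref{eq:count}. Otherwise let $\nu=\#\cI\in[1,n-1]$ and $L=\log(e+V)$. Group the indices $\bk$ according to $2^a\le S(\bk)<2^{a+1}$, and put $U_a=(2^{-a/p'}V)^q$. By \eqref{eq:count}, the $q$th power of the norm is dominated by
\[
 \sum_{0\le a\le p'\log_2V}2^aU_a^{q/s}(1+a)^{\nu-1}\bigl(\log(e+U_a)\bigr)^{(n-\nu-1)q/s}.
\]
The factor $2^aU_a^{q/s}$ is geometric in $a$, with ratio $2^{1-q^2/(p's)}$. There are three cases.
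\begin{itemize}
\item If $q^2>p's$, the terms near $a=0$ dominate. The sum is then at most $CV^{q^2/s}L^{(n-2)q/s}\lesssim\Psi(V^q)^{q/s}$.
\item If $q^2<p's$, the last terms dominate, and there $U_a\simeq1$. The sum is at most $CV^{p'}L^{\nu-1}\lesssim\Psi(V^{p'})$.
\item If $q^2=p's$, then $q\le s$, because $s\ge p'$. There are $O(L)$ terms, each at most $CV^{p'}L^{n-2}$, so the sum is again at most $C\Psi(V^{p'})$. \qedhere
\end{itemize}
\end{proof}

Together with Proposition~\ref{prop:testing} and Remark~\ref{rem:models}, this proves \eqref{eq:main}.

\section{Bi-Parameter Sparse Operators on the Diagonal}\label{sec:diag}

In this section $\cS_i$ is a finite sparse family in a measure space $X_i$, and we write
\[
 \sigma=w^{1-p'},\qquad K=[w]_{A_p(\cS)},\qquad \ell=\log(e+K).
\]
The letters $I,I'$ denote members of $\cS_1$, and $J,J'$ denote members of $\cS_2$. For $R=I\times J$, the sets $E_R=E_I\times E_J$ are pairwise disjoint.

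For $x\in Q\in\cS_i$, define the \emph{depth}
\[
 k(x,Q)=\#\{Q'\in\cS_i:x\in Q'\subset Q\}.
\]
For $a\in\{1,2,4,\dots\}$ put
\[
 Q^a=\{x\in Q:a\le k(x,Q)<2a\},\qquad Q^{\le a}=\{x\in Q:k(x,Q)\le a\}.
\]
The sets $Q^a$ partition $Q$. For fixed $a$, each of the families $(Q^a)_Q$ and $(Q^{\le a})_Q$ has \emph{overlap} at most $a$, meaning that no point lies in more than $a$ of its members.

The first lemma is the counterpart of Lemma~\ref{lem:budget}.

\begin{lemma}\label{lem:depth}
Let $B=K^{1/(p-1)}$. There is $c>0$ such that
\begin{equation}\label{eq:depth}
 \sum_{I,J}\sigma(I\times J)^{1-p}\Bigl(\int_{I^a\times J^b}f\sigma\Bigr)^p\lesssim ab\,e^{-c\sqrt{ab/B}}\norm f^p_{L^p(\sigma)}.
\end{equation}
Moreover, $M_\cS f=\sup_{R\in\cS}\avg f_R\one_R$ satisfies $\norm{M_\cS}_{L^p(w)\to L^p(w)}\lesssim B\ell$.
\end{lemma}

\begin{proof}
From $|R|\lesssim|E_R|\le w(R)^{1/p}\sigma(E_R)^{1/p'}$ we get $\sigma(R)\lesssim B\sigma(E_R)$. Hence $\sum_{R'\subset R}\sigma(R')\le CB\sigma(R)$, and by iteration
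\[
 \sum_{R\supset R_1\supset\dots\supset R_j}\sigma(R_j)\le(CB)^j\sigma(R),
\]
where the inclusions need not be strict. If $R=I\times J$, then a point of $I^a\times J^b$ lies in $R_j$ for at least $(ab)^j/j!^2$ of these chains. Therefore
\[
 \sigma(I^a\times J^b)\le\Bigl(\frac{CBj^2}{ab}\Bigr)^j\sigma(R).
\]
Taking for $j$ a small multiple of $\sqrt{ab/B}$, we obtain $\sigma(I^a\times J^b)\lesssim e^{-c\sqrt{ab/B}}\sigma(R)$. Now \eqref{eq:depth} follows from H\"older's inequality and the overlap bound. Finally,
\[
 \norm{M_\cS(f\sigma)}_{L^p(w)}^p\le\sum_R\avg{f\sigma}_R^pw(R)\le K\sum_R\sigma(R)^{1-p}\Bigl(\int_Rf\sigma\Bigr)^p.
\]
Minkowski's inequality in $(a,b)$ and \eqref{eq:depth} give $\norm{M_\cS}\lesssim(KB)^{1/p}\ell=B\ell$.
\end{proof}

Until the end of Part~III below, $p=2$. We abbreviate $\norm f=\norm f_{L^2(\sigma)}$ and $\norm g=\norm g_{L^2(w)}$, and likewise for pieces of $f$ and $g$. The symbol $\avg g^w_Q$ denotes the mean with respect to $w$.

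The next lemma is a version of the one-parameter estimate of \cite{FH,HL}, with overlaps in place of $A_\infty$-characteristics. We need to record which sets are responsible for each of its two terms.

\begin{lemma}\label{lem:onepar}
Let $\mathcal Q$ be a finite sparse family with $\avg w_Q\avg\sigma_Q\le K$ for $Q\in\mathcal Q$. For each $g$ there is a subfamily $\cN(g)\subset\mathcal Q$ with the following properties.
\begin{enumerate}[label=\normalfont(\alph*)]
\item $\sum_{Q\in\cN(g)}(\avg g^w_Q)^2w(Q)\lesssim\ell\norm g^2$.
\item Let $Q^\circ,Q^\bullet\subset Q$ be families with overlaps at most $L\ge1$ and $L'\ge1$, respectively. Then, for every $f$,
\[
 \sum_{Q\notin\cN(g)}\frac1{|Q|}\int_{Q^\circ}f\sigma\int_{Q^\bullet}gw\lesssim(K\ell L')^{1/2}\norm f\norm g.
\]
The sum over all $Q\in\mathcal Q$ obeys the same bound with $\max(L,L')$ in place of $L'$.
\end{enumerate}
\end{lemma}

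\begin{proof}
Form the principal sets of $g$. They are the maximal sets of $\mathcal Q$ and, recursively inside each principal set $G$, the maximal sets $Q$ with $\avg g^w_Q>2\avg g^w_G$. Let $\pi_gQ$ be the smallest principal set containing $Q$, and let $M^w$ be the maximal operator of the means $\avg\cdot^w_Q$. Then $\avg g_Q^w\le2\avg g^w_{\pi_gQ}$, and by Doob's inequality
\[
 \sum_G(\avg g_G^w)^2w(G)\lesssim\norm{M^wg}_{L^2(w)}^2\lesssim\norm g^2.
\]
Put $\cN(g)=\{Q:m(Q)-m(\pi_gQ)<C_0\ell\}$. Sets of one generation are disjoint, so (a) holds. Define $\pi_f$ and $\cN(f)$ in the same way, using $\sigma$.

We have $|Q|^{-1}\le K^{1/2}(\sigma(Q)w(Q))^{-1/2}$, and
\[
 \sum_Q\frac1{w(Q)}\Bigl(\int_{Q^\bullet}gw\Bigr)^2\le L'\norm g^2.
\]
By the Cauchy--Schwarz inequality and (a) for $f$, the sets in $\cN(f)$ contribute at most $C(K\ell L')^{1/2}\norm f\norm g$. By symmetry, those in $\cN(g)$ contribute at most $C(K\ell L)^{1/2}\norm f\norm g$.

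For any other $Q$, let $P$ be the smaller of $\pi_fQ$ and $\pi_gQ$. Then $m(Q)-m(P)\ge C_0\ell$, and the term of $Q$ is at most
\[
 4K|Q|\inf_PM^\sigma f\,\inf_PM^wg.
\]
If $C_0$ is large, \eqref{eq:decay} shows that the sets $Q$ with a given $P$ satisfy $\sum|Q|\lesssim K^{-1}|E_P|$. So the remaining terms add up to at most $C\int M^\sigma f\,M^wg\lesssim\norm f\norm g$, where we used $\sigma w=1$.
\end{proof}

The lemma applies to every \emph{row} $\{I\times J\}_I$ and to every \emph{column} $\{I\times J\}_J$ of $\cS$.

\begin{proof}[Proof of \eqref{eq:diag}]
Let $p=2$ and $\norm f=\norm g=1$. We split $\int A_\cS(f\sigma)gw$ into the pieces
\[
 \Lambda=\Lambda(a,b,a',b')=\sum_{I,J}\frac1{|I||J|}\int_{I^a\times J^b}f\sigma\int_{I^{a'}\times J^{b'}}gw.
\]

\textbf{Part I: Reductions.} The Cauchy--Schwarz inequality and \eqref{eq:depth}, for both weights, give
\[
 \Lambda\lesssim(Kaba'b')^{1/2}\exp\bigl(-c\sqrt{ab/K}-c\sqrt{a'b'/K}\bigr).
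\]
For large $C_1$, the pieces with $\max(ab,a'b')>C_1K\ell^2$ thus have a bounded sum. There are $O(\ell^4)$ other pieces, and we show that each of them is $O(K\ell^2)$. We may exchange the two variables, and we may exchange $(f,\sigma)$ with $(g,w)$. So we can assume that
\begin{equation}\label{eq:wlog}
 ab\lesssim K\ell^2,\qquad b/b'\ge\max(1,a/a').
\end{equation}

Write $I'\preceq I$ if $I'\subset I$ and $m(I')-m(I)<2a'$. Write $J'\preceq J$ if $J'\subset J$ and $m(J')-m(J)<2b$. A point of $I^{a'}$ lies in $(I')^{\le a'}$ for exactly $a'$ sets $I'$, and all of them satisfy $I'\preceq I$. The same holds for $J^b$, and therefore
\begin{equation}\label{eq:average}
 \one_{I^{a'}}\le\frac1{a'}\sum_{I'\preceq I}\one_{(I')^{\le a'}},\qquad
 \one_{J^b}\le\frac1b\sum_{J'\preceq J}\one_{(J')^{\le b}}.
\end{equation}
Let $g_{I'}$ be the restriction of $g$ to $(I')^{\le a'}\times X_2$, and $f_{J'}$ that of $f$ to $X_1\times(J')^{\le b}$. Then
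\[
 \sum_{I'}\norm{g_{I'}}^2\le a',\qquad \sum_{J'}\norm{f_{J'}}^2\le b,
\]
and the first inequality in \eqref{eq:average} gives
\begin{equation}\label{eq:triple}
 \Lambda\le\frac1{a'}\sum_{I',J}\Bigl(\sum_{I\succeq I'}\frac1{|I||J|}\int_{I^a\times J^b}f\sigma\Bigr)\int_{I'\times J^{b'}}g_{I'}w.
\end{equation}
Call $(I',J)$ \emph{near} if $I'\times J$ belongs to the family $\cN(g_{I'})$ of the column of $I'$, and \emph{far} otherwise.

\textbf{Part II: Factorization.} Define $F=\sum_{I',J'}F(I',J')\one_{E_{I'}\times E_{J'}}$, where
\[
 F(I',J')=\sum_{I\succeq I'}\frac1{|I||J'|}\int_{I^a\times J'}f_{J'}\sigma.
\]
The sets $I^\bullet=\bigcup_{I'\preceq I}E_{I'}$ have overlap at most $2a'$, and on $X_1\times E_{J'}$ we have
\[
 F=\sum_I\Bigl(\frac1{|I||J'|}\int_{I^a\times J'}f_{J'}\sigma\Bigr)\one_{I^\bullet\times E_{J'}}.
\]
Apply Lemma~\ref{lem:onepar}(b) and duality in the row of $J'$, and sum the squares over $J'$. This gives
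\begin{equation}\label{eq:F}
 \norm F_{L^2(w)}^2\lesssim K\ell\max(a,a')\,b.
\end{equation}

Let $F_{I'}$ be the restriction of $F$ to $E_{I'}\times X_2$. The sets $J^\circ=\bigcup_{J'\preceq J}E_{J'}$ have overlap at most $2b$. By the second inequality in \eqref{eq:average}, the bracket in \eqref{eq:triple} is at most
\[
 \frac1{b|J|}\sum_{J'\preceq J}|J'|F(I',J')\lesssim\frac1{b|I'||J|}\int_{I'\times J^\circ}F_{I'}.
\]
We now apply Lemma~\ref{lem:onepar}(b) in the column of $I'$ to the functions $F_{I'}w$ and $g_{I'}$. Note that $(F_{I'}w)\sigma=F_{I'}$ and $\norm{F_{I'}w}_{L^2(\sigma)}=\norm{F_{I'}}_{L^2(w)}$. By \eqref{eq:F} and \eqref{eq:wlog}, the far pairs contribute to \eqref{eq:triple} at most a constant times
\[
 \frac{(K\ell b')^{1/2}}{a'b}\sum_{I'}\norm{F_{I'}}_{L^2(w)}\norm{g_{I'}}
 \lesssim K\ell\Bigl(\frac{\max(a,a')\,b'}{a'b}\Bigr)^{1/2}\le K\ell.
\]
For the sum over all pairs, the same estimate holds with $b'$ replaced by $\max(b,b')=b$. If $a\le a'$, the result is again $O(K\ell)$, and we are done.

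\textbf{Part III: The near pairs when $a>a'$.} For integers $j\ge0$ let
\[
 \mathcal W_j=\{I:ja'\le m(I)<(j+1)a'\},\qquad Y_j=\bigcup_{I\in\mathcal W_j}I^a,\qquad f_{J,j}=f\one_{Y_j\times J^b}.
\]
A point lies in $I^a$ for at most $a$ sets $I$, and these have consecutive generations. So it lies in at most $2a/a'$ of the sets $Y_j$, and
\[
 \sum_{J,j}\norm{f_{J,j}}^2\le2ab/a'.
\]
Next, let
\[
 G_{J,j}=\sum_{I'}\avg{g_{I'}}^w_{I'\times J}\one_{I'\times J},
\]
summed over those $I'$ for which $(I',J)$ is near and $ja'\le m(I')<(j+3)a'$. The sets in this sum have overlap at most $3a'$, and each $I'$ occurs for at most three values of $j$. Hence Lemma~\ref{lem:onepar}(a) gives
\[
 \sum_{J,j}\norm{G_{J,j}}_{L^2(w)}^2\lesssim a'\sum_{I'}\ell\norm{g_{I'}}^2\le(a')^2\ell.
\]
The near part of \eqref{eq:triple} is at most
\[
 \frac1{a'}\sum_{J,j}\ \sum_{I\in\mathcal W_j}\frac1{|I||J|}\int_{I\times J}f_{J,j}\sigma\int_{I\times J}G_{J,j}w.
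\]
The family $\mathcal W_j$ has overlap at most $a'$. We use Lemma~\ref{lem:onepar}(b) in the row of $J$, and then the Cauchy--Schwarz inequality in $(J,j)$. By \eqref{eq:wlog}, the last sum is dominated by
\[
 \frac1{a'}(K\ell a')^{1/2}\Bigl(\frac{ab}{a'}\Bigr)^{1/2}a'\ell^{1/2}=\ell(Kab)^{1/2}\lesssim K\ell^2.
\]
We have proved that $\norm{A_\cS}_{L^2(w)\to L^2(w)}\lesssim K\ell^6$.

\textbf{Part IV: Other exponents.} We use Rubio de Francia extrapolation, in the form given in \cite{Duo}. Let $1<p<2$, let $f\in L^p(w)$ be positive, and let $\mu\lesssim K^{1/(p-1)}\ell$ be the norm of $M_\cS$ on $L^p(w)$ from Lemma~\ref{lem:depth}. The function $H=\sum_{j\ge0}(2\mu)^{-j}M_\cS^jf$ satisfies
\[
 f\le H,\qquad \norm H_{L^p(w)}\le2\norm f_{L^p(w)},\qquad M_\cS H\le2\mu H.
\]
For $w_0=wH^{p-2}$ and $R\in\cS$ we have
\[
 \avg{w_0}_R\le\avg w_R\bigl(2\mu/\avg H_R\bigr)^{2-p},\qquad
 \avg{w_0^{-1}}_R\le\avg\sigma_R^{p-1}\avg H_R^{2-p}.
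\]
Thus $[w_0]_{A_2(\cS)}\le K(2\mu)^{2-p}\lesssim K^{1/(p-1)}\ell$. Moreover,
\[
 \norm{A_\cS f}_{L^p(w)}\le\norm{A_\cS f}_{L^2(w_0)}\norm H_{L^p(w)}^{1-p/2},\qquad
 \norm f_{L^2(w_0)}\le\norm f_{L^p(w)}^{p/2}.
\]
So the case $p=2$ implies \eqref{eq:diag} for $p<2$. The range $p>2$ follows by duality, since $[\sigma]_{A_{p'}(\cS)}=K^{1/(p-1)}$.
\end{proof}

\begin{proof}[Proof of the bound in Corollary~\ref{cor:bergman}]
The Carleson boxes over the arcs of a dyadic grid on the circle form a sparse family in the disc, with their top halves as the sets $E_Q$. For suitable finitely many grids,
\[
 |1-z\bar\zeta|^{-2}\lesssim\sum_{\text{grids}}\ \sum_Q|Q|^{-1}\one_Q(z)\one_Q(\zeta),
\]
where $Q$ runs over these boxes; see \cite{PR,APR}. Multiplying two such estimates, we dominate the Bergman projection of the bidisc by finitely many operators $A_\cS$.
\end{proof}

\section{Sharpness}\label{sec:sharp}

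One family of weights serves on and off the diagonal. We use the tower of the standard grids at the origin, and write $R_0=[0,1)^d$.

\begin{proposition}\label{prop:sharp}
Let $1<p\le q<\infty$, $\alpha=\frac1q+\frac1{p'}$ and $1\le r\le\infty$. Let $A$ be the operator \eqref{eq:op} with the sum restricted to the rectangles $R_\bk$, $\bk\ge0$. For every $t\ge1$ there is a weight $w$ with
\[
 [w]_{pq}\lesssim t,\qquad \norm A_{L^p(w^p)\to L^q(w^q)}\gtrsim t\,\Phi(t).
\]
\end{proposition}

\begin{proof}
Let $B\ge1$ and $\rho_i(x)=\max(1,|x_i|)^{d_i}$. Put
\[
 h=\inf\Bigl\{\prod_i\rho_i^{a_i-1}:0<a_i\le1,\ \prod_ia_i=\frac1B\Bigr\},\qquad u=\one_{R_0}+\frac hB.
\]
The function $\rho_i^{a_i-1}$ is an $A_1$-weight on $\R^{d_i}$ with constant $O(1/a_i)$. So each product in the infimum has mean over a rectangle $R$ at most $CB$ times its value at any $x\in R$. It follows that $\avg h_R\lesssim Bh(x)$. Also $\avg{\one_{R_0}}_R\lesssim\prod_i\rho_i(x)^{-1}\le h(x)$. Therefore
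\begin{equation}\label{eq:A1}
 \avg u_R\lesssim B\inf_Ru\quad\text{for all rectangles }R.
\end{equation}
Let $\mathcal H=\{\bk:k_i\ge1,\ \prod_ik_i\le B\}$, so that $\#\mathcal H\simeq\Psi(B)$ by \eqref{eq:count}. For $\bk\in\mathcal H$ we may choose $a_i\le1/k_i$ in the infimum. This gives
\begin{equation}\label{eq:flat}
 u\lesssim(B|E_\bk|)^{-1}\quad\text{on }E_\bk.
\end{equation}

First take $B=t^{p'}$ and $w=u^{-1/p'}$. Then $[w]_{pq}\lesssim t$ by \eqref{eq:A1}. The function $f=\one_{R_0}$ has $\norm f_{L^p(w^p)}\le1$, and $Af\gtrsim|E_\bk|^{-\alpha}$ on $E_\bk$. By \eqref{eq:flat},
\[
 \int(Af)^qw^q\gtrsim\sum_{\bk\in\mathcal H}|E_\bk|^{1-\alpha q}(B|E_\bk|)^{q/p'}\simeq t^q\Psi(t^{p'}).
\]

Next take $B=t^q$ and $w=u^{1/q}$, so that again $[w]_{pq}\lesssim t$. Let $f=\sum_{\bk\in\mathcal H}|E_\bk|^{\alpha-1}\one_{E_\bk}$. By \eqref{eq:flat}, $\norm f_{L^p(w^p)}\lesssim t^{-1}(\#\mathcal H)^{1/p}$. On $R_0$ we have $w\ge1$ and $Af\gtrsim(\#\mathcal H)^{1/r}$. Hence the norm of $A$ is at least $c\,t\,\Psi(t^q)^{1/r-1/p}$. One of these two weights gives the assertion.
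\end{proof}

For $p<q$, the proposition completes the proof of Theorem~\ref{thm:main}; for bounded $t$ one uses $w=1$.

For $p=q$, $r=1$ and $n=2$, the operator $A$ is a bi-parameter sparse operator, and $[w^p]_{A_p(\cS)}\le[w]_{pp}^p$. So the best bound in \eqref{eq:diag} is at least a constant times
\[
 K^{\max(1,\frac1{p-1})}\bigl(\log(e+K)\bigr)^{1/\min(p,p')}.
\]
This completes the proof of Theorem~\ref{thm:diag}. We recall that a logarithmic excess of this kind has been announced by Lerner for the strong maximal operator, and we claim no novelty for the phenomenon itself on the diagonal.

Finally, the power in Corollary~\ref{cor:bergman} is sharp because of the one-variable examples of \cite{PR}, which read as follows. Let $P$ be the Bergman projection of the bidisc, let $\sigma(z)=|1-z_1|^{\varepsilon-2}$ with $\varepsilon$ small, and let $w=\sigma^{1-p}$. Then $K\simeq\varepsilon^{1-p}$.

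Let $z_1$ lie in a Stolz angle at $1$, and put $\delta=|1-z_1|$. For a small fixed $c$, the region $|1-\zeta_1|\le c\delta$ contributes to $P\sigma(z)$ a term of modulus comparable to $\varepsilon^{-1}\delta^{\varepsilon-2}$. The rest of the bidisc contributes $O(\delta^{\varepsilon-2})$. Since the Stolz angle carries a fixed proportion of the mass of $\sigma$, we obtain
\[
 \norm{P\sigma}_{L^p(w)}\gtrsim\varepsilon^{-1}\norm\sigma_{L^p(w)}\simeq K^{1/(p-1)}\norm\sigma_{L^p(w)}.
\]
The power $1$ follows by duality.

\end{document}
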